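\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\HH}{\mathbb H}\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}\newcommand{\Qnd}{\mathcal Q^{\mathrm{nd}}}
\newcommand{\bR}{\mathbf R}\newcommand{\bS}{\mathbf S}
\newcommand{\fh}{\mathfrak h}\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\GL}{GL}
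\DeclareMathOperator{\U}{U}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Pic}{Pic}

\title[Connectivity of spaces of flat symplectic connections]
{The exact connectivity of the space of flat $\Sp(2n,\RR)$-connections on a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An $\Sp(2n,\RR)$-bundle of degree $d$ on a closed oriented surface of genus $g\geq2$ has a flat connection precisely when $m=n(g-1)-|d|$ is non-negative. We prove that its space of flat connections is exactly $(2m-1)$-connected. The only exception is the trivial $\Sp(2,\RR)$-bundle. This determines the homotopy groups of the representation spaces in degrees below $2m$. For $n\geq3$ we also find the fundamental group of every component of the character variety. The proof uses Morse theory on the singular stack of semistable Higgs bundles and a Lefschetz theorem for quadric bundles.
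\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the homotopy type of the space of representations of $\pi_1(X)$ in $G=\Sp(2n,\RR)$, where $X$ is a closed oriented surface of genus $g\geq 2$. A principal $G$-bundle on $X$ is classified by the degree $d$ of a reduction to $\U(n)$. If the bundle comes from a representation, $d$ is called the \emph{Toledo invariant}, and the Milnor--Wood inequality \cite{Tu} says that
\[
m=n(g-1)-|d|
\]
is non-negative. Let $\Hom_d$ be the space of representations with invariant $d$, and $\cR_d$ the space of conjugacy classes of reductive ones.

Garc\'ia-Prada, Gothen and Mundet i Riera \cite{GGM} proved for $n\geq3$ that $\cR_0$ is connected and that $\cR_{\pm n(g-1)}$ has $3\cdot2^{2g}$ components. They expected the remaining $\cR_d$ to be connected, as they are for $n=1$ \cite{Go,Hi} and $n=2$ \cite{GM,GO}. The analogous question for $\U(p,q)$ was answered in \cite{BGGH}. A strategy for counting the non-maximal components for Hermitian groups has been announced by Collier, Garc\'ia-Prada and Heinloth \cite{CGH}.

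We ask the same question for all homotopy groups. Let $\cF_d$ be the space of flat connections on a fixed $G$-bundle of degree $d$. It is a principal bundle over $\Hom_d$ for the based gauge group, so there is a homotopy fibration
\begin{equation}\label{eq:fib}
\cF_d\longrightarrow\Hom_d\longrightarrow\Map_*(X,BG)_d .
\end{equation}
Thus $\cF_d$ measures the difference between flat bundles and topological ones. We determine its connectivity for all $n$, $g$ and $d$ (Theorem~\ref{thm:flat} below).

\begin{theorem}\label{thm:A}
Let $n\geq1$, $g\geq2$ and $m\geq1$.
\begin{enumerate}
\item The space $\cF_d$ is $(2m-1)$-connected.
\item If $(n,d)\neq(1,0)$, then $\pi_{2m}(\cF_d)\neq0$. For $n\geq2$ this group has rank at least $2^{2g}-1$.
\item If $(n,d)=(1,0)$, then $\cF_d$ is weakly contractible.
\end{enumerate}
\end{theorem}

For $m=0$ the space $\cF_d$ is known to be non-empty and disconnected, that is, exactly $(-1)$-connected. So the extra components of maximal representations are the first case of a phenomenon which occurs in degree $2m$ for every Toledo invariant. For representations we obtain the following strengthening of the main theorem of \cite{GGM} (see Section~\ref{sec:reps}).

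\begin{theorem}\label{thm:B}
\begin{enumerate}
\item If $|d|<n(g-1)$, then $\Hom_d$ and $\cR_d$ are connected, $\pi_1(\cR_d)\simeq\ZZ^{2g}$, and
\[
\pi_k(\Hom_d)\simeq\pi_k(\U(n))^{2g}\oplus\pi_{k+1}(\U(n))\qquad(1\leq k<2m).
\]
\item If $n\geq3$, each of the $3\cdot2^{2g}$ components of $\cR_{\pm n(g-1)}$ is simply connected.
\end{enumerate}
\end{theorem}

For the compact group $\U(n)$, the exact connectivity was found by Ramras \cite{Ra}, building on Atiyah--Bott \cite{AB} and Daskalopoulos--Uhlenbeck \cite{DU}. For $\GL(n,\CC)$ and $\U(p,q)$, Bradlow, Garc\'ia-Prada and Gothen \cite{BGG} computed homotopy groups in a range, under coprimality conditions that make the moduli spaces smooth.

As in \cite{Hi,GGM,BGG}, we use the $\CC^*$-action on Higgs bundles. There are two main steps. The first compares quadric bundles, which are the minima of the Hitchin functional, with vector bundles (Theorem~\ref{thm:quadric}). The second controls the other critical sets. Their descending cones are singular, and the Lefschetz theorem alone gives only half the connectivity available in the smooth case. However, the variables of high weight do not occur in the equations of the cone, so they count twice. An inequality for Hodge bundles (Proposition~\ref{prop:index}) shows that the resulting count is always at least $2m$.

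Several tools are adapted from elsewhere. The approximation of stacks of bundles by Quot schemes is due to Bifet, Ghione and Letizia \cite{BGL}. Lemmas~\ref{lem:conley} and~\ref{lem:stratum} are forms of Braden's hyperbolic localization \cite{Br}; compare also \cite{Wi}. The filtrations of Section~\ref{sec:strata} are Simpson's \cite{Si2}, made canonical by Kempf's method \cite{Ke}. Lemma~\ref{lem:strings} is in the spirit of the inequalities of \cite{BCGT,BGGH}. Closed attracting sets like those of Section~\ref{sec:sharp} were studied by Hausel and Hitchin \cite{HH}.

Section~\ref{sec:prelim} contains background. Section~\ref{sec:quadric} treats non-degenerate quadric bundles. Section~\ref{sec:strata} stratifies the stack of Higgs bundles and reduces the problem to the open stratum, which is studied in Section~\ref{sec:open}. The main results are deduced in Section~\ref{sec:main}.

\section{Higgs bundles and representations of surface groups}\label{sec:prelim}

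\subsection{Higgs bundles and moduli stacks}

Give $X$ a complex structure, with canonical bundle $K$. Fix $p\in X$ and put $h=g-1$. We often omit tensor product signs.

An $\Sp(2n,\RR)$-Higgs bundle consists of a vector bundle $V$ of rank $n$ and sections $\beta\in H^0(S^2V\,K)$, $\gamma\in H^0(S^2V^*K)$. It is semistable if and only if the ordinary Higgs bundle
\[
E=V\oplus V^*,\qquad \Phi=\begin{pmatrix}0&\beta\\ \gamma&0\end{pmatrix}
\]
is semistable \cite[\S3.5]{GGM}. Its deformation complex is $C\colon\fh\to\fm K$, where $\fh=\End V$ and $\fm=S^2V\oplus S^2V^*$, so that $\fh\oplus\fm=S^2E$. The space $\HH^2(C)$ is dual to the space of sections of $\fm$ commuting with $\Phi$. It vanishes if $(E,\Phi)$ is stable.

A pair $(V,\gamma)$ is a \textbf{quadric bundle}. We call it \textbf{non-degenerate} if $\det\gamma$ is not identically zero; this forces $\deg V\leq nh$. In rank $n$ and degree $d$, let $\cB$, $\Qnd$ and $\cH$ be the stacks of vector bundles, of non-degenerate quadric bundles, and of semistable Higgs bundles. Subscripts $n,d$ are added when needed. Dualizing $V$ identifies the maps $\cH\to\cB$ in degrees $d$ and $-d$.

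Let $\bR$ be the moduli space of semistable Higgs bundles with a frame of $V_p$, so that $\cH=[\bR/\GL_n]$. By the GIT construction \cite{Sc,Si}, $\bR$ is quasi-projective, with a linearized action of $\GL_n\times\CC^*$, where $\CC^*$ scales $\Phi$. It has a good quotient $\bR\to\cM_d$ by $\GL_n$. The space $\cM_d$ is covered by $\CC^*$-invariant affine open sets, and each of its points has a limit as $t\to0$.

All our stacks are increasing unions of quotient stacks. Their homotopy types are defined by the Borel construction.

\subsection{Non-abelian Hodge theory}

Let $\bS$ be the moduli space of solutions of Hitchin's equations with a unitary frame at $p$. There are continuous $\U(n)$-equivariant injections of $\bS$ into $\Hom_d$ and $\bR$, inducing homeomorphisms $\cR_d\simeq\bS/\U(n)\simeq\cM_d$ \cite{GGM2,Si}. A point in either image has a closed orbit, and its stabilizer in $\U(n)$ is maximal compact in its full stabilizer. For $\mathrm{SL}(2,\CC)$, a version of the next statement is proved in \cite{DWW} using heat flows.

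\begin{proposition}\label{prop:naht}
The homotopy fibre of $\cH\to\cB$ is weakly equivalent to $\cF_d$.
\end{proposition}

\begin{proof}
By \cite{RS}, $\Hom_d$ deformation retracts, $\U(n)$-equivariantly and along orbit closures, onto its set of minimal vectors. This set meets exactly the closed orbits, each in one $\U(n)$-orbit. The retraction maps $\bS$ onto it, covering the identity of $\cR_d$. This map is injective on each orbit, because the stabilizers are already maximal compact, and it is proper. So it is a homeomorphism, and $\bS\to\Hom_d$ is a homotopy equivalence. The same argument applies to $\bS\to\bR$ over each affine open subset of $\cM_d$, so this map is a weak equivalence too.

Over $\bS\times X$ the two universal bundles reduce to the same framed $\U(n)$-bundle. Hence the second map in \eqref{eq:fib} is equivalent to the map from $\bR$ to the stack of framed vector bundles, whose homotopy type is $\Map_*(X,B\U(n))_d$ by \cite{AB}. Dividing by $\GL_n$ does not change the homotopy fibre.
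\end{proof}

\subsection{Topological tools}

A map is \textbf{$k$-connected} if its homotopy fibres are $(k-1)$-connected. It is \textbf{$k$-acyclic} if its relative cohomology, or equivalently homology, vanishes in degrees $\leq k$ for all local systems on the target. Both conditions are empty for $k<0$. A $k$-acyclic map which is bijective on $\pi_0$ and $\pi_1$ is $k$-connected, by the Hurewicz theorem. In a smooth stack, the inclusion of the complement of a closed substack of codimension $\geq c$ is $(2c-1)$-connected.

We use the Lefschetz theorem with singularities \cite[Part II, \S1.2]{SMT} in the following form.

\begin{theorem}\label{thm:lef}
Let $U$ be an affine variety, locally defined by $r$ equations in a smooth variety of dimension $e$. The inclusion in $U$ of the complement of a large ball is $(e-r-1)$-connected. In particular, a weighted homogeneous cone defined by $r$ equations in $\CC^e$ has an $(e-r-2)$-connected link.
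\end{theorem}

\begin{lemma}\label{lem:fibre}
Let $A\to A'$ be a map of semialgebraic spaces, both proper over a locally compact semialgebraic space $B$. If it is $k$-connected over each point of $B$, then it is $k$-connected.
\end{lemma}

\begin{proof}
The preimages of a small ball around $b\in B$ retract onto the fibres over $b$. So the map is $k$-connected over each member of a basis of open sets. A space is the homotopy colimit of the preimages of such a basis \cite{DI}, and homotopy colimits preserve $k$-connected maps.
\end{proof}

We also apply this to families of punctured cones, which become proper after division by $\RR_{>0}$.

\begin{lemma}\label{lem:conley}
Let $\CC^*$ act linearly on a quasi-projective variety $P$, and let $Z$ be a component of the fixed locus. Let $Z^+$ and $Z^-$ be the sets of points with a limit in $Z$ as $t\to0$ and as $t\to\infty$. If $Z^+$ is closed, then $P$ is the homotopy pushout of
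\[
P\setminus Z^+\longleftarrow Z^-\setminus Z\longrightarrow Z^-.
\]
\end{lemma}

\begin{proof}
Embed $P$ in $\PP(N_-\oplus N_0\oplus N_+)$, where the subscripts are the signs of the weights and $Z\subset\PP(N_0)$. Let $B\subset\PP(N_0)$ be an open set with $B\cap\overline P=Z$. By excision we may replace $P$ by its open subset $\{[x_0]\in B\}$, which lies in a vector bundle over $B$. There $Z^\pm=\{x_\mp=0\}$. By exhaustion we may work over a compact semialgebraic subset of $B$.

Choose continuous semialgebraic size functions $|x_\pm|$ which are multiplied by $|t|^{\pm1}$ under the action. For small $\delta$ the box $D=\{x\in P:|x_\pm|\leq\delta\}$ is compact. Put $W=\{|x_+||x_-|<\epsilon\}$ with $\epsilon\ll\delta^2$. The flow retracts $W$ onto $W\cap D$, and $W\setminus Z^+$ onto $W\cap\{|x_-|=\delta\}$. For small $\epsilon$ these retract onto $(Z^+\cup Z^-)\cap D\simeq Z^-$ and onto $Z^-\cap\{|x_-|=\delta\}\simeq Z^-\setminus Z$. Now use the open cover $P=W\cup(P\setminus Z^+)$.
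\end{proof}

We use the lemma also for a union $Z$ of components, when $Z^+\to Z$ is continuous, by treating the components one at a time.

\section{Non-degenerate quadric bundles}\label{sec:quadric}

This section is devoted to the following result.

\begin{theorem}\label{thm:quadric}
For $0\leq d\leq nh$, the map $\Qnd\to\cB$ is $2m$-connected.
\end{theorem}

\subsection{Extensions by a line bundle}

Let $(W,\gamma_W)$ be a non-degenerate quadric bundle of rank $n-1$. The torsion sheaf $T=W^*K/W$ has length $\tau=2(n-1)h-2\deg W$. The meromorphic extension of $\gamma_W$ to $W^*K$ induces a pairing $\langle\ ,\ \rangle$ on $T$, with values in polar parts of sections of $K$. Put $e=d-\deg W$. Let $\Lambda(W)$ be the stack of triples $(N,s,q)$, where $N$ is a line bundle of degree $e$, $s\in\Hom(N,T)$, $q$ is a meromorphic section of $N^{-2}K$ with polar part $-\langle s,s\rangle$, and $(s,q)\neq0$.

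\begin{lemma}\label{lem:lambda}
The map $\Lambda(W)\to\cB_{1,e}$ is $2m$-connected.
\end{lemma}

\begin{proof}
Choose $x\in X$ outside the support of $T$. Framing $N_x$ replaces $\cB_{1,e}$ by the variety $\Pic^e$ and does not change the homotopy fibre. Let $\Lambda_k$ be the variety of framed triples in which $q$ may also have a pole of order $\leq k$ at $x$. It is a family of punctured cones over $\Pic^e$, with $s$ of weight $1$ and $q$ of weight $2$. For large $k$ its fibres are punctured affine spaces of large dimension. By Lemma~\ref{lem:fibre}, it suffices to show that $\Lambda_k\to\Lambda_{k+1}$ is $2m$-connected for all $k\geq0$.

The leading coefficient of $q$ at $x$ makes $\Lambda_{k+1}\setminus\Lambda_k$ a fibre bundle over $\CC^*$. Let $U$ be its fibre. Choose an effective divisor $D$, disjoint from $x$, which annihilates $T$. The pairs $(N,q)$ with $q\in H^0(N^{-2}K(D+(k+1)x))$ of leading coefficient $1$ form a finite cover of a symmetric power of the affine curve $X\setminus\{x\}$. Since $U$ is closed in a vector bundle over this cover, it is affine. For large $D$, Riemann--Roch shows that $U$ is locally cut out in a smooth variety with expected dimension
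\[
g+\tau+\chi(N^{-2}K((k+1)x))-1=2m+k+1 .
\]
A small conical neighbourhood of $\Lambda_k$ retracts onto $\Lambda_k$ and meets $U$ in a neighbourhood of infinity. By excision and Theorem~\ref{thm:lef}, the map $\Lambda_k\to\Lambda_{k+1}$ is $(2m+k)$-connected.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:quadric}}

For $n=1$ this is Lemma~\ref{lem:lambda} with $W=0$. Let $n\geq2$, and put $A=\mathcal O(-ap)^{\oplus(n-1)}$ and $B=\mathcal O(-bp)$ with $b\gg a\gg0$. Let $Q$ be the Quot scheme of rank $n$ bundles $V\supset A\oplus B$ of degree $d$. Let $Y$ be the variety of triples $(V,\gamma_A,\gamma_B)$, where $V\in Q$, the form $\gamma_A\in H^0(S^2A^*K)$ is non-degenerate, $\gamma_B\in H^0(B^{-2}K)$, and $\gamma_A\oplus\gamma_B$ extends holomorphically to $V$. Put $Y_0=\{\gamma_B=0\}$.

\smallskip\noindent\textbf{1.} \emph{Reduction to $Y$.} The fibre of $Y\setminus Y_0\to\Qnd$ over $(V,\gamma)$ consists of a map $u\colon A\to V$ with $u^*\gamma$ non-degenerate, together with a non-zero map from $B$ to the line bundle $u(A)^\perp$. Work over an open substack of finite type. For large $a$, the spaces $\Hom(A,V)$ form a vector bundle. The degenerate $u$ have arbitrarily large codimension in it, because the values of $u$ at any fixed number of points are independent. For $b\gg a$, the second map ranges over a punctured vector space of large dimension. So $Y\setminus Y_0\to\Qnd$ becomes arbitrarily highly connected over this substack. The same holds for $Q\to\cB$.

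Hence, along a rapidly increasing sequence of pairs $(a,b)$, the homotopy colimit of the maps $Y\setminus Y_0\to Q$ is $\Qnd\to\cB$. It suffices to show that $Y\to Q$ and $Y\setminus Y_0\to Y$ are $2m$-connected.

\smallskip\noindent\textbf{2.} \emph{A torus action.} Let $\CC^*$ act on $Y$ and $Q$ by automorphisms of $B$, so that $\gamma_B$ has weight $2$. The fixed points of $Y$ have $\gamma_B=0$ and $V=W\oplus N$, with $W\supset A$ and $N\supset B$. Let $Z_j$ be the set of those for which $W/A$ has length $j$. Since $\deg W\leq(n-1)h$, the range of $j$ does not depend on $b$.

The sets $Z_j^+$ partition $Y$. On $Z_j^+$, the limit $W$ is the saturation of $A$ in $V$, so $\bigcup_{i\leq j}Z_i^+$ is open. The sets $Z_j^-$ partition $Y_0$. On $Z_j^-$, the limit $W$ is the projection of $V$ to the meromorphic sections of $A$, so $\bigcup_{i\leq j}Z_i^-$ is closed. A point of $Z_j^-$ over $W\oplus N$ is the graph of an arbitrary homomorphism from $W/A$ to the polar parts of $N$. So $Z_j^-\to Z_j$ is a vector bundle of rank $j$, pulled back from the corresponding bundle for $Q$.

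\smallskip\noindent\textbf{3.} \emph{The map $Y\to Q$.} By Lemma~\ref{lem:conley}, both spaces are built compatibly by attaching these vector bundles along the complements of their zero sections. Those with $j>m$ change the spaces by $(2m+1)$-connected maps. Let $j\leq m$ and $a\gg0$. The forms on $W$ make up a vector bundle over the fixed locus of $Q$, and $Z_j$ is the complement in it of a subset of large codimension. Hence $Y\to Q$ is $2m$-connected.

\smallskip\noindent\textbf{4.} \emph{The map $Y\setminus Y_0\to Y$.} Remove $Z_0^-,Z_1^-,\dots$ in turn, applying Lemma~\ref{lem:conley} to the inverse action. It suffices to show that $Z_j^+\setminus Z_j\to Z_j$ is $2m$-connected. A point of $Z_j^+$ over $W\oplus N$ has $V=W^*K\times_TN$ for a unique $s\colon N\to T$ vanishing on $B$. The form is holomorphic on $V$ exactly when $q=\gamma_B$, viewed on $N$, has polar part $-\langle s,s\rangle$.

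Now forget the inclusion $B\to N$, in both $Z_j^+\setminus Z_j$ and $Z_j$. The fibres of these two forgetful maps are punctured vector spaces of dimension at least $h^0(NB^{-1})-\tau$. So both are highly connected for $b\gg a$. What remains is the family of maps $\Lambda(W)\to\cB_{1,e}$, parametrized by $(W,\gamma_W)$. It is $2m$-connected by Lemmas~\ref{lem:lambda} and~\ref{lem:fibre}. \qed

\section{Hodge bundles and the stratification of $\cH$}\label{sec:strata}

\subsection{Optimal filtrations}

Consider increasing filtrations $V_{\leq w}$ by subbundles, indexed by rational weights, with graded pieces $V_w$. Giving $V_w^*$ the weight $-w$ defines a filtration of $E$. Call the filtration \textbf{admissible} if $\Phi(E_{\leq w})\subset E_{\leq w+1}K$. Its graded object is then a \textbf{Hodge bundle}: a graded Higgs bundle whose field has weight one. Order the pairs
\[
\nu=\Bigl(-\sum w\deg V_w,\ -\sum(w+1)^2\rk V_w\Bigr)
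\]
lexicographically, and denote the first entry by $f$.

\begin{lemma}\label{lem:optimal}
A semistable Higgs bundle $x$ has a unique admissible filtration maximizing $\nu$. Its graded object is semistable.
\end{lemma}

\begin{proof}
Frame $x$. By the Rees construction, admissible filtrations with semistable graded object, split at $p$, correspond to rational cocharacters $(\zeta,1)$ of $\GL_n\times\CC^*$ under which $x$ has a limit in $\bR$. All these limits lie over $\lim_{t\to0}t[x]\in\cM_d$. Let $P\subset\bR$ be the preimage of an invariant affine neighbourhood of that point. Let the group act on $\CC$ through its second factor. The orbit closure of $(x,1)$ in the affine variety $P\times\CC$ meets $P\times0$. By Kempf's theorem \cite{Ke}, for the norm $\sum(\zeta_i+t)^2+t^2$, such cocharacters exist, and those of least norm define a unique filtration.

It remains to see that $f$ is maximal exactly when the graded object is semistable. If it is unstable, perturbing the weights by a small multiple of its Harder--Narasimhan filtration increases $f$. Suppose it is semistable, and let $E'_{\leq w}$ be another admissible filtration. The images of $E_{\leq w}\cap E'_{\leq w+u}$ in the $E_w$ form an invariant subsheaf $G_u$ of the graded object. Hence $f'-f=\frac12\int\deg G_u\,du\leq0$.
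\end{proof}

We call this filtration \textbf{optimal} and write $\nu(x)$ for its invariant. Fixing its weights, ranks and degrees defines a \textbf{stratum} $\cS=[S/\GL_n]$. The theory of Kempf and Hesselink (see \cite{Ho}), applied on finitely many sets $P$, shows that there are finitely many strata and that the optimal filtration remains optimal for the graded object. Flags of subsheaves have limits, and saturating them increases $f$. So $\cH_\leq=\{\nu\leq\nu(\cS)\}$ is open, and $\cS$ is closed in it.

Let $\lambda=(\zeta,1)$ be a cocharacter defining $\cS$, and let $P^\pm=LU^\pm$ be the associated opposite parabolic subgroups of $\GL_n$. Then $S\simeq\GL_n\times_{P^+}Z^+$, where $Z$ is a union of components of the fixed locus of $\lambda$ in $\bR_\leq$. We call $\cZ=[Z/L]$ the \textbf{centre} of $\cS$. It is a closed substack of $\cZ^-=[Z^-/P^-]$.

\begin{lemma}\label{lem:stratum}
For any local system $\mathcal L$, the restriction
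$H^*(\cH_\leq,\cH_\leq\setminus\cS)\to H^*(\cZ^-,\cZ^-\setminus\cZ)$
is an isomorphism.
\end{lemma}

\begin{proof}
Let $i$ be the inclusion of $S$, and let $u=\dim U^-$. The source is $H^*_{\GL_n}(S,i^!\mathcal L)=H^*_L(Z^+,i^!\mathcal L|_{Z^+})$. On the open set $U^-\times Z^+\subset S$, the complex $i^!\mathcal L$ is pulled back from $Z^+$. So the Thom class of $1\in U^-$ identifies the source with $H_L^{*+2u}(\bR_\leq,\bR_\leq\setminus Z^+)$. Projecting $S$ to $\GL_n/P^+$ shows that $S\cap Z^-=U^-\times Z$. So the same Thom class identifies the target with $H_L^{*+2u}(Z^-,Z^-\setminus Z)$. These two groups agree by Lemma~\ref{lem:conley}.
\end{proof}

Call a stratum \textbf{small} if all its weights lie in $[-\frac12,\frac12]$, and \textbf{large} otherwise.

\subsection{An inequality for Hodge bundles}

Write a semistable Hodge bundle as $E=\bigoplus E_i$, where the index $i$ records a weight and a label, $V$ or $V^*$. Let $i^*$ be the dual index. A \textbf{string} of length $\ell=b-a+1$ is a sequence of indices with weights $a,a+1,\dots,b$ and alternating labels. We identify it with the graded bundle $\bigoplus_{k=a}^bK^{(a+b)/2-k}$, for a fixed square root of $K$. Its \emph{top} is the term of weight $b$, and its \emph{bottom} is the term of weight $a$.

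\begin{lemma}\label{lem:strings}
Let $c_i$ be real numbers with $c_{i^*}=-c_i$. There is a sum of strings $\tilde E$, invariant under duality, such that $\rk\tilde E_i=\rk E_i$ for all $i$ and $\sum c_i\deg E_i\leq\sum c_i\deg\tilde E_i$.
\end{lemma}

\begin{proof}
The generic fibre of $E$ is a representation of a union of quivers of type $A$ over $\CC(X)$. Use the slope $\mu(F)=\sum c_i\rk F_i/\rk F$. Refine the Harder--Narasimhan filtration to one with stable factors, of slopes $\mu_1\geq\mu_2\geq\cdots$. Stable representations are indecomposable, so each factor has the ranks of a string. The collection of factors is unique, hence invariant under duality. Let $\tilde E$ be the sum of these strings.

The filtration extends to one by invariant subbundles $F_j\subset E$. The factor $F_j/F_{j-1}$ is a chain of line bundles $L_a,\dots,L_b$ with non-zero maps $L_k\to L_{k+1}K$. So $\delta_k=\deg L_k-h(a+b-2k)$ is non-decreasing, and $\sum\delta_k=\deg F_j/F_{j-1}$. Stability gives $\sum_{k\geq l}(c_k-\mu_j)\leq0$, with equality for $l=a$. Summation by parts yields $\sum c_k\delta_k\leq\mu_j\deg F_j/F_{j-1}$. Adding over $j$, and using $\deg E=0$ and $\deg F_j\leq0$, we get
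\[
\sum c_i(\deg E_i-\deg\tilde E_i)\leq\sum(\mu_j-\mu_{j+1})\deg F_j\leq0.\qedhere
\]
\end{proof}

The deformation complex of a Hodge bundle is the sum of the complexes $C_k\colon\fh_k\to\fm_{k+1}K$. Put $I_k=-\chi(C_k)$.

\begin{proposition}\label{prop:index}
Let $w$ be the largest weight of a semistable Hodge bundle $E$. If $w>\frac12$, then
\[
\sum_{0<k<2w-1}I_k+2\sum_{k\geq2w-1}I_k\geq2m .
\]
\end{proposition}

\begin{proof}
Write the left side as $\sum\omega(k)I_k$, where $\omega(k)=0,1,2$ for $k\leq0$, $0<k<2w-1$, $k\geq2w-1$. Note that $\omega(k)+\omega(2w-1-k)=2$. By duality we may assume that $w$ occurs in $V^*$. We prove that $\sum\omega(k)I_k\geq2(nh-d)$, whatever the sign of $d$. For fixed ranks, both sides are affine functions of the degrees. By Lemma~\ref{lem:strings}, we may therefore assume that $E$ is a sum of strings.

The Clebsch--Gordan rule then decomposes $S^2E$ into strings. By Riemann--Roch, such a string of length $\ell$ contributes $\ell h$ to $I_k$ if its top lies in $\fh_k$, or if its bottom lies in $\fm_{k+1}$. All other terms cancel. In the same way,
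\[
nh-d=h\sum\ell(s),
\]
summed over the strings $s$ of $E$ whose top is in $V$.

Let $s_0$ be a shortest string with top of weight $w$ in $V^*$, and let $\ell_0$ be its length. Let $s$ have length $\ell$ and top of weight $b$ in $V$, and put $k=w+b\geq0$. Then $s_0\otimes s\subset S^2E$ contains a string of length $\ell+\ell_0-1$ with top in $\fh_k$. If $\ell_0\leq\ell$, then $s_0\otimes s^*$ contains a string of length $\ell-\ell_0+1$ with bottom in $\fm_{w-b}$, which contributes to $I_{2w-1-k}$. (If $s^*=s_0$, then $\ell_0$ is odd, so this string does lie in $S^2s_0$.) These ends are distinct for distinct $s$. Their weighted contribution, divided by $h$, is at least
\[
\omega(k)(\ell+\ell_0-1)+(2-\omega(k))(\ell-\ell_0+1)=2\ell+2(\omega(k)-1)(\ell_0-1).
\]
This is at least $2\ell$ if $k>0$. If $k=0$, then $s$ is a single term of weight $-w$. So $s^*$ is a candidate for $s_0$, and $\ell_0=1$. Summing over $s$ finishes the proof.
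\end{proof}

\subsection{Large strata}

\begin{proposition}\label{prop:large}
For a large stratum and any local system, $H^j(\cH_\leq,\cH_\leq\setminus\cS)=0$ for $j<2m$.
\end{proposition}

\begin{proof}
Automorphisms of $z\in Z$ preserve its optimal filtration, so $\HH^0(C_k)=0$ for $k>0$. Locally on $Z$ we can therefore choose homogeneous functions on $Z^-$ which restrict to coordinates on the orbits $U^-z$. By induction on the weight, their zero set is a slice for $U^-$. Hence $\cZ^-\to\cZ$ is a family of affine cones.

The fibre over $z$ classifies the deformations $(\bar\partial+\alpha,\Phi+\phi)$ with $\alpha\in\Omega^{0,1}(\fh_{>0})$ and $\phi\in\Omega^{1,0}(\fm_{>1})$, modulo $\exp\Omega^0(\fh_{>0})$. Solving the holomorphicity equation weight by weight identifies it with the zero set of the Kuranishi map
\[
\kappa\colon\bigoplus_{k>0}\HH^1(C_k)\longrightarrow\bigoplus_{k>0}\HH^2(C_k).
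\]
This map is polynomial, preserves weights and has no linear term. Since $\fm_{k+1}=0$ for $k>2w-1$, all equations have weight $\leq2w-1$. So the variables of weight $\geq2w-1$ do not occur in them.

Each such variable suspends the link twice. Apply Theorem~\ref{thm:lef} to the cone in the other variables. By Proposition~\ref{prop:index}, the whole link is $(2m-2)$-connected. Lemmas~\ref{lem:fibre} and~\ref{lem:stratum} now give the result.
\end{proof}

\subsection{Small strata}

For a vector bundle $V$, let $V'$ be the part of its Harder--Narasimhan filtration with slopes $\geq0$. It is the largest subsheaf of maximal degree. Put $V''=V/V'$, and write $n',d',m'$ and $n'',d'',m''$ for the invariants of $V'$ and $V''$. Fixing $(n',d')$ gives a smooth stratum $\cB(n',d')\subset\cB$. The open stratum $\cB^\circ$ is given by $V'=V$ if $d\geq0$, and by $V'=0$ if $d<0$. Each other stratum is homotopy equivalent to $\cB^\circ_{n',d'}\times\cB^\circ_{n'',d''}$. Its normal bundle $H^1(\Hom(V',V''))$ has rank
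\[
I=n'n''h+n''d'-n'd''\geq2 .
\]
Since $d'\geq0>d''$, we have $I+m'\geq nh+1$ and $I+m''\geq nh+d'$. If $d'=0$, then $m<nh$. So in all cases
\begin{equation}\label{eq:slack}
I+\min(m',m'')\geq m+1 .
\end{equation}

Every filtration with weights in $[-\frac12,\frac12]$ is admissible, and has $f=\int_{-1/2}^{1/2}\deg V_{\leq w}\,dw-\frac d2$. The best of these gives weight $-\frac12$ to $V'$ and $\frac12$ to $V''$. Call its invariant $\nu_0(V)$. The level sets of $\nu_0$ are the $\cB(n',d')$, and its sublevel sets are open. We have $\nu(x)\geq\nu_0(V)$, with equality exactly on the small strata.

The small stratum over $\cB^\circ$ is open in $\cH$. It is homotopy equivalent to its centre, which we call $\cN=\cN_{n,d}$. By uniqueness, the optimal filtration of a direct sum is the sum of the optimal filtrations. So the small stratum over $\cB(n',d')$ has centre $\cN_{n',d'}\times\cN_{n'',d''}$. For it, $\cZ^-$ is the pull-back of the normal bundle above.

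We shall prove by induction on $n$ that
\begin{equation}\tag{$*_n$}
\cN_{n,d}\to\cB^\circ_{n,d}\ \text{ is $(2m-1)$-acyclic for every $d$.}
\end{equation}

\begin{proposition}\label{prop:reduce}
Let $m\geq1$, and assume $(*_k)$ for $k<n$. For any local system on $\cB$, the restriction $H^j(\cB,\cH)\to H^j(\cB^\circ,\cN)$ is bijective for $j<2m$ and injective for $j=2m$. Moreover, $\cN\to\cH$ is $1$-connected.
\end{proposition}

\begin{proof}
Filter $\cH$ by $\nu$ and $\cB$ by $\nu_0$. At each value above the minimum we get a map $H^j(\cB_\leq,\cB_<)\to H^j(\cH_\leq,\cH_<)$. Its target is a sum over strata. The large ones contribute nothing for $j<2m$. By Lemma~\ref{lem:stratum} and the Thom isomorphism, the component for the small one, which may be empty, is
\[
H^{j-2I}(\cB^\circ_{n',d'}\times\cB^\circ_{n'',d''})\longrightarrow H^{j-2I}(\cN_{n',d'}\times\cN_{n'',d''}).
\]
By hypothesis and \eqref{eq:slack}, this is bijective for $j\leq2m$. So each map of pairs is bijective for $j<2m$ and injective for $j=2m$. This proves the first statement.

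For any local system on $\cH$, the non-open strata contribute nothing in degrees $\leq1$. So its sections over $\cH$ and over $\cN$ agree, which gives the second statement.
\end{proof}

\section{The open stratum}\label{sec:open}

\subsection{Codimension estimates}

Let $d\geq0$. Then $\cN$ consists of the quadric bundles $(V,\gamma)$ for which the constant weight $-\frac12$ is optimal, and the open stratum is obtained by adding an arbitrary $\beta$. Explicitly, $(V,\gamma)\in\cN$ if and only if
\begin{equation}\label{eq:lex}
(\deg V_1+\deg V_2,\ \rk V_1+\rk V_2)\leq(d,n)
\end{equation}
lexicographically, for all subbundles $V_1\subset V_2\subset V$ with $\gamma(V_1,V_2)=0$. The condition on degrees is semistability \cite[\S3.1]{GGM}. To see that \eqref{eq:lex} is necessary, use the weights $-\frac12-\epsilon,-\frac12,-\frac12+\epsilon$. To see that it is sufficient, apply it to $V_{\leq-1/2-u}\subset V_{<-1/2+u}$ and integrate over $u>0$.

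Let $\cQ$ be the stack of quadric bundles such that $\ker\gamma$ has no non-zero subsheaf of degree $\geq0$. This is an open condition, and $\cQ$ contains $\cN$ and $\Qnd$. The obstruction space is dual to $H^0(S^2\ker\gamma)=0$, so $\cQ$ is smooth. Call $(V,\gamma)\in\cQ$ \textbf{good} if $(V',\gamma|_{V'})\in\cN_{n',d'}$, and \textbf{bad} otherwise.

\begin{lemma}\label{lem:codim}
\begin{enumerate}
\item $\cQ\setminus\Qnd$ has codimension $\geq m+1$. Hence $\cQ\to\cB$ is $2m$-connected.
\item If $n\neq2$, the bad locus has codimension $\geq m+1$.
\item If $n=2$, the bad locus is the closed set $\bigcup_{l>d/2}\Sigma_l$, where $\Sigma_l$ is the locus on which $V$ has an isotropic line subbundle of degree $l$. Each $\Sigma_l$ is smooth and connected, of codimension $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
We count quadric bundles equipped with a flag. Their deformation complex is $\fp\to\fs K$, where $\fp\subset\End V$ preserves the flag and $\fs\subset S^2V^*$ expresses the vanishing conditions on $\gamma$. In the two cases below this map is generically surjective, by Witt's theorem. So the stack of such objects is smooth, and its image in $\cQ$ has codimension at least $-\chi(\End V/\fp)+\chi((S^2V^*/\fs)K)$.

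First take the flag $N\subset V'\subset V$, where $N=\ker(\gamma|_{V'})$ has rank $k\geq1$ and degree $e$, and $\gamma$ is non-degenerate. We have $\bar m=m'-kh+e\geq0$, because $V'/N$ is non-degenerate. The bound is
\begin{equation}\label{eq:ker}
I+m'+(2k-1)\bar m+\tbinom k2h-ke .
\end{equation}
The same formula applies to the flag $\ker\gamma\subset V$, with $I=0$ and $m$ in place of $m'$. There $e<0$, and (1) follows, using Theorem~\ref{thm:quadric}.

Next take $\gamma$ non-degenerate and an isotropic subbundle of rank $r\leq n/2$ and degree $a$. The bound is
\begin{equation}\label{eq:iso}
m+(n-2r)a+(r-1)\bigl(m+a-\tfrac12rh\bigr).
\end{equation}
This exceeds $m$ if $n\geq3$, $a>0$ and $m+a>rh$.

To prove (2), let $(V,\gamma)$ be bad and non-degenerate. Then $n\geq3$. If $(V',\gamma)$ is semistable, it can violate \eqref{eq:lex} only by being degenerate. Its kernel has degree $e\leq0$, and \eqref{eq:ker} and \eqref{eq:slack} apply. If $V$ has a subbundle of slope $>h$, its first Harder--Narasimhan step is isotropic, and \eqref{eq:iso} applies. In the remaining case there are $V_1\subset V_2\subset V'$ with $\gamma(V_1,V_2)=0$ and $\deg V_1+\deg V_2>d'$. Let $r$ and $a$ be the rank and degree of $V_1$. Then $a>0$, since $\deg V_2\leq d'$. Also $\rk V_2\leq n-r$, so $a>d-(n-r)h=rh-m$. Again \eqref{eq:iso} applies.

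For $n=2$, the description of the bad locus is read off from \eqref{eq:lex}. On $\Sigma_l$ the form is non-degenerate, and the isotropic line $A$ is the Harder--Narasimhan subbundle. So $\Sigma_l$ is smooth, of codimension $m$ by \eqref{eq:iso}. It contracts onto the connected locus of hyperbolic bundles $A\oplus A^{-1}K(-D)$, with $D$ effective of degree $m$.
\end{proof}

\subsection{The induction}

\begin{proposition}\label{prop:induct}
Statement $(*_n)$ holds for all $n$. For $m\geq1$, the map $\cH\to\cB$ is $(2m-1)$-acyclic, and it is $2m$-acyclic if $n\neq2$.
\end{proposition}

\begin{proof}
Assume $(*_k)$ for $k<n$, and let $d\geq0$, $m\geq1$. Let $\cG(n',d')$ be the good locus over a non-open stratum $\cB(n',d')$. Any quadric bundle with $(V',\gamma)\in\cN_{n',d'}$ lies in $\cQ$. So degenerating $V$ to $V'\oplus V''$ gives a homotopy equivalence
\[
\cG(n',d')\simeq\cN_{n',d'}\times\cB^\circ_{n'',d''}.
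\]

Along $\cG(n',d')$, the map $\cQ\to\cB$ is transverse to $\cB(n',d')$. To see this, it suffices to show that $\HH^2(\fp\to S^2V^*K)=0$, where $\fp$ preserves $V'$. Let $N=\ker(\gamma|_{V'})$. The groups $\HH^2$ of the graded pieces of this complex are dual to $H^0(S^2N)$, $H^0(N\otimes V'')$ and $H^0(S^2V'')$. These vanish, because all slopes of $N$ and $V''$ are negative.

Let $\Sigma$ be the closure of the bad locus. Put $c=2m$ if $n\neq2$, and $c=2m-1$ if $n=2$. By Lemma~\ref{lem:codim}, $\cQ\setminus\Sigma\to\cB$ is $c$-connected, and the good points of $\Sigma$ have codimension $\geq m+1$ in $\cQ$. By induction and \eqref{eq:slack}, the map $\cG(n',d')\setminus\Sigma\to\cB(n',d')$ is $(2m+1-2I)$-acyclic. By the Thom isomorphism, the non-open strata contribute nothing to $H^j(\cB,\cQ\setminus\Sigma)$ for $j\leq2m+1$. Every local system on $\cB^\circ$ extends to $\cB$, since $I\geq2$. It follows that $\cN\setminus\Sigma\to\cB^\circ$ is $c$-acyclic, and hence so is $\cN\to\cB^\circ$.

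By Proposition~\ref{prop:reduce}, $\cH\to\cB$ is $c$-acyclic. By duality this also holds for $d<0$. Proposition~\ref{prop:reduce} then gives $(*_n)$ for $d<0$.
\end{proof}

\subsection{Rank two}

\begin{proposition}\label{prop:two}
Let $n=2$, $d\geq0$ and $m\geq1$. Then $\cH\to\cB$ is $2m$-acyclic. If $m=1$, the kernel of $\pi_1\cN\to\pi_1\cB$ dies in $\pi_1\cH$.
\end{proposition}

\begin{proof}
Put $\cQ_l=\cQ\setminus\bigcup_{j>l}\Sigma_j$.

\smallskip\noindent\textbf{1.} \emph{The map $\cQ_h\to\cB$ is $2m$-acyclic.} Fix distinct points $x_1,\dots,x_m$. For a line bundle $A$ of degree $l\geq h$, give $W=A\oplus A^{-1}K$ the hyperbolic form. The subsheaves $V\subset W$ obtained by one elementary modification at each $x_i$ define a map $c_l\colon(\PP^1)^m\to\cQ_l$. For $l>h$ it meets $\Sigma_l$ only at the point where $A\subset V$. It does so transversally, because $A$ is rigid as an isotropic subbundle of $W$. Since $\Sigma_l$ is connected, $c_l$ generates $H_{2m}(\cQ_l,\cQ_{l-1})$ for any local coefficients.

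As maps to $\cB$, all the $c_l$ are homotopic, since the stack of bundles $W$ framed at the $x_i$ is connected. Comparing with $c_h$, we see that $H_{2m}(\cQ_l,\cQ_{l-1})\to H_{2m}(\cB,\cQ_{l-1})$ is zero. So $H_j(\cB,\cQ_{l-1})\to H_j(\cB,\cQ_l)$ is injective for $j\leq2m$. The colimit of these groups is $H_j(\cB,\cQ)=0$, which proves the claim.

If $m=1$, then $c_l$ also shows that a meridian of $\Sigma_l$ bounds a disc in $\cQ_{l-1}$. Hence $\pi_1\cQ_h=\pi_1\cQ=\pi_1\cB$.

\smallskip\noindent\textbf{2.} \emph{Lifting to $\cH$.} Every point of $\cQ_h\setminus\cN$ has a destabilizing line $A\subset V$. Let $\cU$ be the stack of $(V,\beta,\gamma)$ with $(V,\gamma)\in\cQ_h$, such that either $(V,\gamma)\in\cN$ or $\beta$ has non-zero image in $H^0((V/A)^2K)$. This is an open condition. Over $\cN$ and $\cG(1,l)$ we obtain exactly the small strata of $\cH$.

Over $\Sigma_l$, with $d/2<l\leq h$, the preimage is non-empty because $\deg V/A\geq-h$. At its points, the weights $-\frac32$ on $A$ and $\frac12$ on $V/A$ give a graded object with $(E,\Phi)$ stable. So they are smooth points of $\cH$, and $\HH^2(C_{\leq0})=0$. The complex $C_{\leq0}$ governs the deformations that preserve the isotropic line $A$. Hence $\cU\to\cQ_h$ is transverse to $\Sigma_l$.

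Filter both stacks by increasing $l$, with $\cG(1,l)$ before $\Sigma_l$. Over $\cN$ the map is a homotopy equivalence. Over $\cG(1,l)$, the map on cohomology with supports is bijective in degrees $\leq2m$, as in Proposition~\ref{prop:reduce}. Over $\Sigma_l$, both groups vanish below degree $2m$, and the map is injective in degree $2m$ because $\Sigma_l$ is connected. So $\cU\to\cQ_h$ is $2m$-acyclic, and $H^{2m}(\cB,\cU)=0$.

The injection $H^{2m}(\cB,\cH)\to H^{2m}(\cB^\circ,\cN)$ factors through this group. Together with Proposition~\ref{prop:induct}, this proves the first statement. If $m=1$, the kernel of $\pi_1\cN\to\pi_1\cQ_h$ is normally generated by meridians of the $\Sigma_l$ with $l\leq h$. By transversality, these bound discs in $\cU$.
\end{proof}

\section{Homotopy groups: main results}\label{sec:main}

\subsection{Connectivity of $\cH\to\cB$}

\begin{theorem}\label{thm:higgs}
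If $m\geq1$, the map $\cH\to\cB$ is $2m$-connected.
\end{theorem}

\begin{proof}
We may assume $d\geq0$. The map is $2m$-acyclic by Propositions~\ref{prop:induct} and~\ref{prop:two}. So it is bijective on $\pi_0$ and surjective on $\pi_1$, and it remains to prove injectivity on $\pi_1$. Since $\pi_1\cN\to\pi_1\cH$ is onto, it suffices that the kernel of $\pi_1\cN\to\pi_1\cB$ dies in $\cH$. For $(n,m)=(2,1)$ this is Proposition~\ref{prop:two}. Otherwise $\cQ\setminus\cN$ has codimension $\geq2$, so $\pi_1\cN=\pi_1\cQ=\pi_1\cB$.
\end{proof}

\subsection{Classes in degree $2m$}\label{sec:sharp}

The next construction extends that of the $2^{2g}$ Hitchin components to all Toledo invariants.

\begin{proposition}\label{prop:sharp}
Let $n\geq2$ and $m\geq1$. The homotopy fibre $F$ of $\cH\to\cB$ satisfies $\dim H^{2m}(F;\QQ)\geq2^{2g}-1$.
\end{proposition}

\begin{proof}
Let $d\geq0$. Consider admissible filtrations which give a complete flag $F_1\subset\dots\subset F_{2n}=E$, where $L_i=F_i/F_{i-1}$ has weight $i-n-\frac12$ and comes from $V$ exactly when $i$ is odd. Write $\deg L_i=(2n+1-2i)h-\mu_i$ for $i\leq n$. Since $\deg V=d$,
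\begin{equation}\label{eq:alt}
\mu_1-\mu_2+\mu_3-\cdots=m .
\end{equation}
Let $\cS\subset\cH$ be the locus where there is such a flag with $\mu=(m,0,\dots,0)$. Then $\deg F_i=i(2n-i)h-m>0$ for $0<i<2n$. So no $F_i$ is invariant, and all maps $L_i\to L_{i+1}K$ are non-zero. The graded object is therefore stable, and $\cS$ is an attracting set in the smooth locus of $\cH$. On it, $\theta=L_n$ is a square root of $K$. This splits $\cS$ into $2^{2g}$ parts $\cS_\theta$. Each is non-empty: take $L_i=\theta^{2n+1-2i}$ for $i\leq n$, and twist $L_1$ by $-D$ with $D$ effective of degree $m$.

The locus $\cS$ is closed. Indeed, a limit point has a flag whose degrees are at least as large. Again all maps $L_i\to L_{i+1}K$ are non-zero, so $\mu_1\geq\dots\geq\mu_n\geq0$. Also $\sum\mu_i\leq m$. With \eqref{eq:alt}, this forces $\mu=(m,0,\dots,0)$.

The codimension of $\cS$ is $\sum_{k>0}I_k$. For $m=0$ this vanishes, by the Clebsch--Gordan rule. The factor $L_1^{-1}$ occurs $n-1$ times in $\det\fh_{>0}$ and $n$ times in $\det\fm_{>1}$. So in general the codimension is $m$.

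Thus each $\cS_\theta$ has a class in $H^{2m}_{\CC^*}(\cH;\QQ)$. Choose a Hodge bundle in $\cS$ and tensor it with the $2$-torsion line bundles. This gives fixed points $z_\theta\in\cS_\theta$. The class of $\cS_\theta$ restricts at $z_\theta$ to the product of the normal weights, which is non-zero. It restricts to zero at the other points. So restriction maps $H^{2m}_{\CC^*}(\cH;\QQ)$ onto $\QQ^{2^{2g}}$.

A class coming from $\cB\times B\CC^*$ has the same restriction at all the $z_\theta$, because the Jacobian is connected. Hence the cokernel of $H^{2m}_{\CC^*}(\cB;\QQ)\to H^{2m}_{\CC^*}(\cH;\QQ)$ has dimension $\geq2^{2g}-1$. As $F$ is $(2m-1)$-connected, the Serre spectral sequence embeds this cokernel in $H^{2m}(F;\QQ)$.
\end{proof}

\subsection{Flat connections and representations}\label{sec:reps}

\begin{theorem}\label{thm:flat}
Let $m\geq1$. If $(n,d)=(1,0)$, then $\cF_d$ is weakly contractible. Otherwise it is $(2m-1)$-connected and $\pi_{2m}(\cF_d)\neq0$. For $n\geq2$ this group has rank at least $2^{2g}-1$.
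\end{theorem}

\begin{proof}
The connectivity follows from Proposition~\ref{prop:naht} and Theorem~\ref{thm:higgs}. For $n\geq2$, use Proposition~\ref{prop:sharp} and the Hurewicz theorem.

Let $n=1$. If $d=0$, every Higgs bundle is semistable, and scaling $\Phi$ gives $\cH\simeq\cB$. If $d>0$, then $\cH\simeq\Qnd$. The map $\Qnd\to\cB$ is the pull-back of $\mathrm{Sym}^{2m}X\to\cB_{1,2m}$ along the fibration $V\mapsto V^{-2}K$. By \cite{Ma}, the Betti number $b_{2m+1}$ of $\cB_{1,2m}$ exceeds that of $\mathrm{Sym}^{2m}X$ by $\binom{2g}{2m+1}>0$. So this map is not $(2m+1)$-connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The quotient map $\bS\to\bS/\U(n)\simeq\cR_d$ is surjective on $\pi_1$ at every base point \cite[II.6]{Bre}.

(1) By \eqref{eq:fib}, the map $\Hom_d\to\Map_*(X,B\U(n))_d$ is $2m$-connected. All components of the based mapping space are homotopy equivalent. Their homotopy groups are as stated, because the suspension of $X$ is a wedge of spheres. In particular, the determinant induces an isomorphism $\pi_1\bS\to\pi_1\Pic^d=\ZZ^{2g}$. This factors through the surjection $\pi_1\bS\to\pi_1\cM_d$, which is therefore bijective.

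(2) Let $d=nh$. By \cite[\S\S4, 8]{GGM}, $\gamma$ is an isomorphism and makes $W=VK^{-1/2}$ an orthogonal bundle. There are $2^{2g}$ Hitchin components, which are contractible. For each value $w=(w_1,w_2)$ of the Stiefel--Whitney classes of $W$ there is one further component $\cM_w$, and it contains the points of type $w$ with $\beta=0$.

Here $\cH$ is smooth. Indeed, suppose that $(\beta_0,\gamma_0)\in H^0(\fm)$ commutes with $\Phi$. Then $(\gamma^{-1}\gamma_0,\gamma_0\gamma^{-1})$ is a morphism of semistable Higgs bundles $E\to EK^{-1}$. So $\gamma_0=0$, and $\beta_0=\beta\gamma_0\gamma^{-1}=0$. By smoothness, $\pi_1\cN_w$ surjects onto $\pi_1\cH_w$, and hence onto $\pi_1\cM_w$.

Now $\cN_w$ is the stack of semistable orthogonal bundles of type $w$. The unstable ones have codimension $\geq2$, by \eqref{eq:iso} with $m=0$ and $a>rh$. So $\pi_1\cN_w$ is the group $\Gamma$ of components of the orthogonal gauge group. Since $\pi_1\mathrm{SO}(n)=\ZZ/2$ and $\pi_2\mathrm{SO}(n)=0$, its subgroup of determinant one is $H^1(X,\ZZ/2)$, via the obstruction to lifting to $\mathrm{Spin}(n)$. The product of the reflections in two real line subbundles $L,L'$ has class $w_1(L)+w_1(L')$.

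Let $L$ be a flat real line bundle with $u=w_1+w_1(L)\neq0$. Take flat real line bundles $L_1,L_2$ with $w_1(L_1)+w_1(L_2)=u$. Then $w_2(L_1\oplus L_2)=w_1(L_1)u$ can be prescribed. So, for a suitable choice, $L\oplus L_1\oplus L_2\oplus\RR^{n-3}$ defines a point of $\cN_w$. The reflection in $L$ is an automorphism of this point, so its class dies in $\pi_1\cM_w$. These $2^{2g}-1$ reflections generate $\Gamma$, because their pairwise products exhaust $H^1(X,\ZZ/2)$. Hence $\pi_1\cM_w=1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} M. F. Atiyah and R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A 308 (1983).
\bibitem{BGL} E. Bifet, F. Ghione and M. Letizia, \emph{On the Abel--Jacobi map for divisors of higher rank on a curve}, Math. Ann. 299 (1994).
\bibitem{BCGT} O. Biquard, B. Collier, O. Garc\'ia-Prada and D. Toledo, \emph{Arakelov--Milnor inequalities and maximal variations of Hodge structure}, Compos. Math. 159 (2023).
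\bibitem{Br} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).
\bibitem{BGG} S. B. Bradlow, O. Garc\'ia-Prada and P. B. Gothen, \emph{Homotopy groups of moduli spaces of representations}, Topology 47 (2008).
\bibitem{BGGH} S. B. Bradlow, O. Garc\'ia-Prada, P. B. Gothen and J. Heinloth, \emph{Irreducibility of moduli of semi-stable chains and applications to $\U(p,q)$-Higgs bundles}, in Geometry and Physics II, Oxford Univ. Press, 2018.
\bibitem{Bre} G. E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.
\bibitem{DU} G. Daskalopoulos and K. Uhlenbeck, \emph{An application of transversality to the topology of the moduli space of stable bundles}, Topology 34 (1995).
\bibitem{DWW} G. Daskalopoulos, R. Wentworth and G. Wilkin, \emph{Cohomology of $\mathrm{SL}(2,\CC)$ character varieties of surface groups and the action of the Torelli group}, Asian J. Math. 14 (2010).
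\bibitem{DI} D. Dugger and D. Isaksen, \emph{Topological hypercovers and $\mathbb A^1$-realizations}, Math. Z. 246 (2004).
\bibitem{CGH} O. Garc\'ia-Prada, seminar on work in progress with B. Collier and J. Heinloth, Oxford, 13 October 2025.
\bibitem{GGM} O. Garc\'ia-Prada, P. B. Gothen and I. Mundet i Riera, \emph{Higgs bundles and surface group representations in the real symplectic group}, J. Topol. 6 (2013).
\bibitem{GGM2} O. Garc\'ia-Prada, P. B. Gothen and I. Mundet i Riera, \emph{The Hitchin--Kobayashi correspondence, Higgs pairs and surface group representations}, arXiv:0909.4487.
\bibitem{GM} O. Garc\'ia-Prada and I. Mundet i Riera, \emph{Representations of the fundamental group of a closed oriented surface in $\Sp(4,\RR)$}, Topology 43 (2004).
\bibitem{Go} W. M. Goldman, \emph{Topological components of spaces of representations}, Invent. Math. 93 (1988).
\bibitem{SMT} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.
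\bibitem{GO} P. B. Gothen and A. Oliveira, \emph{Rank two quadratic pairs and surface group representations}, Geom. Dedicata 161 (2012).
\bibitem{HH} T. Hausel and N. Hitchin, \emph{Very stable Higgs bundles, equivariant multiplicity and mirror symmetry}, Invent. Math. 228 (2022).
\bibitem{Hi} N. J. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).
\bibitem{Ho} V. Hoskins, \emph{Stratifications associated to reductive group actions on affine spaces}, Q. J. Math. 65 (2014).
\bibitem{Ke} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).
\bibitem{Ma} I. G. Macdonald, \emph{Symmetric products of an algebraic curve}, Topology 1 (1962).
\bibitem{Ra} D. A. Ramras, \emph{The Yang--Mills stratification for surfaces revisited}, arXiv:0805.2587.
\bibitem{RS} R. W. Richardson and P. J. Slodowy, \emph{Minimum vectors for real reductive algebraic groups}, J. London Math. Soc. 42 (1990).
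\bibitem{Sc} A. Schmitt, \emph{Geometric invariant theory and decorated principal bundles}, European Math. Soc., 2008.
\bibitem{Si} C. T. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I, II}, Publ. Math. IH\'ES 79, 80 (1994).
\bibitem{Si2} C. T. Simpson, \emph{Iterated destabilizing modifications for vector bundles with connection}, Contemp. Math. 522 (2010).
\bibitem{Tu} V. G. Turaev, \emph{A cocycle of the symplectic first Chern class and the Maslov index}, Funct. Anal. Appl. 18 (1984).
\bibitem{Wi} G. Wilkin, \emph{Equivariant Morse theory for the norm-square of a moment map on a variety}, Int. Math. Res. Not. (2019).
\end{thebibliography}

\end{document}
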